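\documentclass{article}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}

\begin{document}
\title{Smith's conjecture on longest cycles holds asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Smith conjectured in 1984 that any two longest cycles in a $k$-connected graph have at least $k$ common vertices. The best known general bound is $k/600$, due to Ma, Ning and Zhao. We prove that they have at least $(1-o(1))k$ common vertices, where the error term depends only on $k$. This is asymptotically best possible, and it also gives the asymptotic form of Hippchen's conjecture on longest paths. The proof rests on two rerouting theorems. The first turns any $o(k)$ disjoint paths in a $k$-connected graph into one cycle of almost the same total length. The second moves the end of a path into a prescribed large set while losing only a small fraction of its length.
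\end{abstract}

\section{Introduction}
Two longest cycles in a $2$-connected graph always meet, and one expects higher connectivity to force a larger intersection. In this paper we determine asymptotically how large it must be. We write $c(G)$ for the length of a longest cycle in a graph $G$.

\subsection{Background}
The following conjecture was recorded by Gr\"otschel~\cite{Gro}; see also Bondy's survey~\cite{Bondy}.

\begin{conjecture}[Smith]\label{conj:smith}
If $k\ge2$ and $G$ is $k$-connected, then two longest cycles of $G$ always share at least $k$ vertices.
\end{conjecture}

\noindent The graph $K_{k,2k}$ shows that $k$ cannot be increased. The conjecture is known for $k\le8$~\cite{Gro,ST}, and when $k$ is at least a suitable constant fraction of the number of vertices~\cite{GV,Gut}. For general graphs, Burr and Zamfirescu obtained the bound $\sqrt k-1$ (see~\cite{CFG}). It was raised to $\Omega(k^{3/5})$ by Chen, Faudree and Gould~\cite{CFG}, to $\Omega(k^{5/8})$ by Groenland, Longbrake, Steiner, Turcotte and Yepremyan~\cite{GLSTY}, to $\Omega(k^{2/3})$ by Ma and Zhao~\cite{MZ}, and to $\Omega(k^{8/11})$ by D.~Chen~\cite{Chen}. Recently Ma, Ning and Zhao~\cite{MNZ} proved the first linear bound, $k/600$. Hippchen~\cite{Hip} made the corresponding conjecture for longest paths.

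The linear bound comes from converting a path that avoids one longest cycle into a detour for that cycle. Each conversion costs a constant factor, for a reason that goes back to an older problem. Bondy and Locke~\cite{BL} showed that a $3$-connected graph with a path of length $p$ has a cycle of length at least $2p/5$, and Locke~\cite{Locke} obtained $\frac{2k-4}{3k-4}p$ in $k$-connected graphs. To reach the correct constant in Conjecture~\ref{conj:smith}, we need conversions that lose almost nothing.

\subsection{Main results}
Our main result is the asymptotic form of Smith's conjecture.

\begin{thm}\label{thm:main}
For every $\eps>0$ there is $k_0$ such that, for all $k\ge k_0$, any two longest cycles in a $k$-connected graph share at least $(1-\eps)k$ vertices.
\end{thm}

\noindent No assumption is made on the order or the circumference of the graph. If we add a vertex adjacent to all others, then the longest paths of the old graph correspond to the longest cycles of the new one. Hippchen's conjecture therefore also holds asymptotically.

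\begin{cor}
Any two longest paths in a $k$-connected graph share at least $(1-o(1))k$ vertices.
\end{cor}

The proof uses two general theorems. Already for $t=1$, the first replaces the limit $2/3$ in Locke's bound by $1$.

\begin{thm}\label{thm:close}
There is an absolute constant $C$ such that, if $k\ge2$ and a $k$-connected graph $G$ contains $t$ disjoint paths with $p$ vertices in total, then
$c(G)\ge\big(1-C(t/k)^{1/30}\big)p$.
\end{thm}

\begin{thm}\label{thm:exit}
For every $\eps>0$ there is $r$ with the following property. Let $H$ be a graph and $T\subseteq V(H)$. Suppose that for every set $Z$ of fewer than $r$ vertices, each vertex of $H-T-Z$ is joined to $T$ by a path in $H-Z$. If $P$ is a path in $H-T$ with $n$ vertices and first vertex $a$, then $H$ has an $(a,T)$-path with at least $(1-\eps)n$ vertices outside $T$.
\end{thm}

Both theorems come from one lemma, which is proved using the dual solution of a minimum cost flow problem. To deduce Theorem~\ref{thm:main}, suppose that longest cycles $X,Y$ share at most $(1-\eps)k$ vertices. Then $Y-X$ contains linearly many paths that are noticeably longer than $c(G)/k$. Theorem~\ref{thm:exit} lets us attach such a path in almost $k$ ways, and one of these costs only about $c(G)/k$ edges. Doing this repeatedly gives a few paths of total length well above $c(G)$, contrary to Theorem~\ref{thm:close}.

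\medskip
Section~2 collects notation and earlier results, and Section~3 contains the rerouting lemma. Theorems~\ref{thm:close}, \ref{thm:exit} and~\ref{thm:main} are proved in Sections~4, 5 and~6. We end with some remarks in Section~7.

\section{Preliminaries}
\subsection{Notations}
Graphs are finite, and \emph{disjoint} means vertex-disjoint. The \emph{length} of a path or cycle is its number of edges, and $v(P)$ is the number of vertices of $P$. An \emph{$(A,B)$-path} meets $A$ only in its first vertex and $B$ only in its last. A set \emph{separates} $A$ and $B$ if it meets every $(A,B)$-path. We write $N_G(U)$ for the set of vertices outside $U$ with a neighbor in $U$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. We freely use the theorems of Menger and K\"onig, and the fact that $c(G)\ge k$ when $G$ is $k$-connected and $k\ge2$; see~\cite{Diestel}.

\subsection{Separating and merging cycles}
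We need two earlier theorems. The bound $O(m^{8/5})$ from~\cite{GLSTY} could replace the first one.

\begin{thm}[Ma and Zhao~\cite{MZ}]\label{thm:MZ}
Two longest cycles with $m$ common vertices can be separated by a set of $O(m^{3/2})$ vertices.
\end{thm}

\begin{thm}[Ma, Ning and Zhao~\cite{MNZ}]\label{thm:MNZ}
If a multigraph has three internally disjoint paths between $a$ and $b$, then for every path $P$ between $a$ and $b$, some cycle through $a$ and $b$ contains at least one sixth of the edges of $P$.
\end{thm}

\begin{prop}\label{prop:short}
If $X$ is a longest cycle of a $k$-connected graph $G$, then every cycle in $G-X$ has length at most $\max\{k,2c(G)/k\}$.
\end{prop}
\begin{proof}
A cycle of length at least $k$ in $G-X$ is joined to $X$ by $k$ disjoint paths. Two of them end at distance at most $c(G)/k$ on $X$, and they give a detour containing at least half of the cycle.
\end{proof}

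Suppose that two disjoint cycles are joined by two disjoint paths whose interiors avoid them. We \emph{merge} the cycles by adding these paths and deleting from each cycle the edges and interior vertices of a subpath between their ends. The next lemma lets us do so cheaply. The use of the Erd\H os--Szekeres theorem for such paths goes back to~\cite{CFG}.

\begin{lemma}\label{lem:merge}
Let $I,I'$ be subpaths of disjoint cycles $C,C'$, joined by $4N^2$ disjoint paths whose interiors avoid $C\cup C'$. Let $Y_1,\dots,Y_h$ be vertex sets. Then two of these paths merge $C$ and $C'$ so that only parts of $I$ and $I'$ are deleted, and at most $(h/N)|Y_i|$ vertices of each $Y_i$ are lost.
\end{lemma}
\begin{proof}
By the Erd\H os--Szekeres theorem, some $2N$ of the paths meet $I$ and $I'$ in the same or in opposite orders. Pairing consecutive ones gives $N$ mergers that delete pairwise disjoint sets. For one of these sets $R$, the sum of $|R\cap Y_i|/|Y_i|$ over the nonempty $Y_i$ is at most $h/N$.
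\end{proof}

\section{A rerouting lemma}
In this section we prove a version of Theorem~\ref{thm:exit} in which a few cycles may split off from the path. The set $\Phi$ below will stand for parts of a larger structure that must not be disturbed.

\begin{define}
Let $H$ be a graph, $T\subseteq V(H)$, and $P$ a path in $H-T$ from $a$ to $b$. Let $a\in\Phi\subseteq V(P)\setminus\{b\}$, and suppose that all edges incident with $\Phi$ belong to $P$. We call $(H,T,P,\Phi)$ an {\bf $r$-system} if, for every set $Z$ of fewer than $r$ vertices, each vertex of $P-\Phi-Z$ is joined to $T$ by a path in $H-\Phi-Z$.
\end{define}

\begin{lemma}\label{lem:core}
Let $q$ be a sufficiently large integer, and let $(H,T,P,\Phi)$ be a $q^{20}$-system with $|\Phi|\le q$ and $n=|V(P)\setminus\Phi|$. Then there are an $(a,T)$-path in $H$ and $O(q)$ cycles in $H-T$, pairwise disjoint, that cover $\Phi$ and all but at most $n/q$ other vertices of $P$.
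\end{lemma}

\begin{proof}
Put $r=q^{20}$ and $K=q^{15}$. If $b$ has a neighbor in $T$, or if $n<r$, then $P$ extends to an $(a,T)$-path; in the second case take $Z=V(P)\setminus(\Phi\cup\{b\})$. So assume that neither holds. Orient $P$ from $a$ to $b$, and write $v^-$ for the predecessor of $v$. A path in $H-\Phi$ is \emph{clean} if its interior avoids $V(P)\cup T$.

\medskip\noindent{\bf Step 1: routes.}
We define a digraph whose nodes are the vertices of $H-T-\Phi$ and a sink $\tau$. Each node $v$ on $P$ has a \emph{retreat arc} $v\to v^-$ of cost $0$. For each node $x$ and each edge $xy$ of $H-\Phi$ there is an arc
\[
x\to y^-\text{ of cost $1$ if }y\in V(P),\qquad x\to\tau\text{ of cost $0$ if }y\in T,\qquad x\to y\text{ of cost $0$ otherwise.}
\]
Arcs whose head would lie in $\Phi$ are omitted. A \emph{route} is a directed path from $b$ to $\tau$.

Let $v_0=b,v_1,\dots,v_s$ be the nodes of a route that lie on $P$. If the route leaves $v_i$ by its retreat arc, we call $v_i$ \emph{dropped}. Otherwise the route describes a \emph{jump} from $v_i$, with interior outside $V(P)\cup T$, that ends at the successor of $v_{i+1}$, or in $T$ if $i=s$. Delete from $P$ the dropped vertices and the edge leaving each $v_i$, and add the jumps. If $y^-$ lies on the route, then it is entered exactly once, so either $y$ is dropped or exactly one jump ends at $y$. Hence all remaining vertices have in-degree and out-degree one, apart from $a$ and one vertex of $T$. We obtain an $(a,T)$-path and some cycles. They are disjoint and cover $\Phi$, and each contains a jump. A cycle may here be an edge traversed twice; such cycles avoid $\Phi$ and will be discarded.

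There are at least $r/3$ internally disjoint routes. Otherwise a set $Z$ of fewer than $r/3$ nodes other than $b,\tau$ meets all routes. Let $R$ be the set of nodes reachable from $b$ without using $Z$, and let $y\in N_{H-\Phi}(R)$. Then $y\notin T$. If $y\notin V(P)$ then $y\in Z$, and if $y\in V(P)$ then $y^-\in Z\cup\Phi\cup R$. Each maximal subpath of $P$ inside $R$ is preceded by a vertex of $Z\cup\Phi$, so there are at most $|Z|+q$ such subpaths. Thus $|N_{H-\Phi}(R)|\le2|Z|+2q<r$, contrary to the definition of an $r$-system.

\medskip\noindent{\bf Step 2: levels.}
Choose $4q$ internally disjoint routes of minimum total cost. Split each node other than $b,\tau$ into two nodes joined by an arc of capacity one, and apply the optimality conditions for minimum cost flows (see~\cite[Chapter 12]{Schrijver}). We get integers $\alpha(v)\le\beta(v)$, with $\alpha(b)=\beta(b)=0$, such that
$\alpha(y)\le\beta(x)+\mathrm{cost}(x\to y)$
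for every arc. Equality holds for the arcs of the chosen routes, and $\alpha(v)=\beta(v)$ for the nodes not on them. Along a chosen route the values increase weakly from $0$ to $d:=\alpha(\tau)$, so we may truncate all values to $[0,d]$. Put $\alpha=0$ and $\beta=d$ on $\Phi$, and $\alpha=\beta=d$ on $T$. Then $\alpha(v^-)\le\beta(v)$ for all $v\in V(P)\setminus\{a\}$, and each edge $xy$ of $H-\Phi$ satisfies
\begin{equation}\label{eq:pot}
\alpha(y^-)\le\beta(x)+1\ \text{ if }y\in V(P),\qquad \alpha(y)\le\beta(x)\ \text{ otherwise.}
\end{equation}

For any route, $d$ is at most its cost plus the sum of $\beta-\alpha$ over its nodes. Summing over $r/3$ internally disjoint routes gives $rd/3\le n+4qd$, so $d\le4n/r$.

We call $\alpha(v)$ the \emph{level} of $v$. An edge \emph{crosses} $t$ if exactly one of its ends has level less than $t$. A vertex $v$ is \emph{wide at} $t$ if $\alpha(v)<t\le\beta(v)$. At most $5q$ vertices are wide at $t$: those in $\Phi$, and at most one on each chosen route. When we walk along $P$ from $b$ to $a$, we can cross $t$ upwards only by leaving such a vertex. Hence $O(q)$ edges of $P$ cross $t$. Let $E_t$ consist of their ends and the vertices wide at $t$, so $|E_t|=O(q)$. We claim that
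\begin{equation}\label{eq:local}
\text{every clean path from level at most $t-1$ to level at least $t+1$ meets $E_t\cup E_{t+1}$.}
\end{equation}
Indeed, if the path avoids $E_t$, then \eqref{eq:pot} shows inductively that $\beta\le t-1$ on all its vertices except the last one, $y$. So $y\in V(P)$ and $\alpha(y^-)\le t$, whence $y\in E_{t+1}$.

\medskip\noindent{\bf Step 3: a family of cycles.}
One of the chosen routes, $Q_0$, has at most $n/(4q)+1$ nodes on $P$. We divide these nodes into \emph{pieces}. Each node with $\alpha<\beta$ is a piece by itself, and the other nodes of a given level form a piece. No arc of cost $1$ occurs between two nodes of one piece, so $Q_0$ traverses each piece by retreat arcs. There are at most two pieces of each level and at most $2d+1$ in all.

Consider the routes whose nodes on $P$ form a subsequence of those of $Q_0$, and which traverse their nodes in any one piece consecutively by retreat arcs. Let $Q$ be one with the fewest nodes on $P$. Then
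\begin{equation}\label{eq:induced}
\text{no clean path joins two vertices that are dropped by $Q$ and lie in different pieces.}
\end{equation}
Suppose that $x,y$ are such vertices, with $x$ earlier on $Q$. Replace the part of $Q$ from $x$ to $y^-$ by a jump along the clean path. If a node outside $P$ is now repeated, remove the closed walk between its two occurrences; this removes all the nodes of some pieces and affects no other piece. We get a route of the same kind that omits $y$, a contradiction.

Apply the construction of Step~1 to $Q$. Close the resulting path into a cycle by an auxiliary edge from its last vertex to $a$. We claim that, for every $t$,
\begin{itemize}
\item[(A)] $O(q)$ edges of these cycles cross $t$, and $O(q)$ of the cycles have $t$ between their lowest and highest levels, inclusive.
\end{itemize}
Each jump starts at the last node of $Q$ in a piece. If it ends at $y\in V(P)$, then $y^-$ is the first node of $Q$ in a piece, and when $y$ has level $t$, either $y^-$ has level $t$ or $y\in E_t\cup E_{t+1}$. So $O(q)$ vertices of $P$ of level $t$ are ends of jumps. By \eqref{eq:pot} and \eqref{eq:local}, an edge of a jump that crosses $t$ is incident with such a vertex or with $E_t\cup E_{t+1}$. This proves the first statement. A cycle counted in the second has an edge crossing $t$ or $t+1$, or a jump starting at level $t$. This proves (A).

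Discard the cycles that avoid $\Phi$ and have fewer than $K$ vertices of $P$. Let $\cC$ be the remaining family. The number of vertices of $P$ that it misses is at most
\begin{equation}\label{eq:loss}
\frac n{4q}+1+K(2d+1)\le\frac n{2q}.
\end{equation}
A path in $H-\Phi$ is \emph{free} if its interior avoids $\cC$ and $T$. Let $Z_t$ consist of $E_{t+1}\cup E_{t+2}\cup E_{t+3}$ and the vertices of $P$ of level $t+1$ or $t+2$ on discarded cycles. Then $|Z_t|=O(qK)$, only $O(q)$ vertices of $Z_t$ lie on $\cC$, and
\begin{itemize}
\item[(B)] no free path in $H-Z_t$ has both a vertex of level at most $t$ and one of level at least $t+3$.
\end{itemize}
To see this, take a minimal such path, starting at its lower end. Its interior vertices have level $t+1$ or $t+2$, and those on $P$ are dropped. By \eqref{eq:local} there are some on $P$, the first having level $t+1$ and the last level $t+2$. Two consecutive ones thus lie in different pieces, contrary to \eqref{eq:induced}.

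\medskip\noindent{\bf Step 4: planning the mergers.}
The \emph{span} of a cycle in $\cC$ is $[-3,d+3]$ if it meets $\Phi$. Otherwise it is the interval from its lowest level minus $3$ to its highest level plus $3$. By (A), every integer lies in at most $\omega=O(q)$ spans. We group the cycles into \emph{clusters}, starting with singletons. The span of a cluster is the union of the spans of its cycles, and will always be an interval.

At stage $j$, let $\sigma_j$ be a cluster whose span has the smallest right end $e_j$. We stop if $e_j>d$, and then at most $\omega$ clusters remain. Otherwise $\sigma_j$ avoids $\Phi$, so it has at least $K$ vertices of $P$. Let $\mathcal A_j$ be the set of the at most $\omega$ clusters whose spans contain $e_j$. Let $Z$ be the union of $Z_{e_j-3}$ and the sets $Z_t$, where $t$ is the left end of the span of a cluster in $\mathcal A_j$. Then $|Z|=O(q^2K)$, and $Z$ has $O(q^2)$ vertices on $\cC$.

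After deleting $Z$ and fewer than $K/2$ further vertices, some vertex of $P$ in $\sigma_j$ remains, and it is still joined to $T$ in $H-\Phi$. By Menger's theorem there are $K/2$ disjoint free paths in $H-Z$ from $\sigma_j$ to $T$ or to other clusters. By (B), all their vertices have level less than $e_j$. So they avoid $T$ and end in clusters of $\mathcal A_j$. At least $K/(2\omega)$ of them end in the same cluster $\sigma_j'$, and we call these \emph{bundle $j$}. By (B) again, all their levels lie in the intersection $J_j$ of the spans of $\sigma_j$ and $\sigma'_j$. We unite $\sigma_j$ and $\sigma'_j$ and go to the next stage.

The interval $J_j$ has right end $e_j$, and $e_1\le e_2\le\cdots$. Every integer lies in at most $\omega$ of the intervals $J_j$, since each such stage reduces the number of spans containing it.

\medskip\noindent{\bf Step 5: carrying out the mergers.}
We go through the stages again. At stage $j$ we merge cycles until $\sigma_j$ and $\sigma'_j$ have become parts of one cycle. We use only subpaths of bundle $j$. When such a subpath is added, we give its interior vertices the \emph{new level} $e_j$; the vertices of $\cC$ keep their levels. A path of a bundle is \emph{intact} if neither of its ends has been deleted. We shall ensure that at least half of each bundle is intact until its stage ends.

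Consider a moment of stage $j$ at which $\sigma_j$ and $\sigma'_j$ belong to different cycles, and let $C$ be the cycle of $\sigma_j$. Each intact path of bundle $j$ has a subpath from $C$ to another current cycle, with interior avoiding all current cycles. An end of this subpath is either an end of the bundle path or a vertex added at some stage $i\le j$. In the latter case $J_i$ meets $J_j$, so $e_i\in J_j$, and the cycle through this vertex contains $\sigma_i$ and hence a cluster of $\mathcal A_j$. Therefore all these ends have new levels in $J_j$, and they lie on at most $\omega$ cycles. In particular, stage $j$ needs at most $\omega$ mergers, and at least $K/(4\omega^2)$ of the subpaths go to the same cycle $C'$.

With respect to the new levels, a merger at stage $i$ adds at most four edges crossing $t$, and none unless $t\in J_i$. So $O(q^2)$ current edges cross any $t$. Cut $C$ and $C'$ at the edges incident with $\Phi$ and the edges with exactly one end of new level in $J_j$; cut a cycle with no such edge once, arbitrarily. This leaves $O(q^2)$ paths. Some two of them are joined by $\Omega(K/q^6)=\Omega(q^9)$ of our subpaths, and these two avoid $\Phi$ and have all their new levels in $J_j$.

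Apply Lemma~\ref{lem:merge} to the following sets. The first consists of the vertices of $P$ on $\cC$ with level in $J_j$. For each $i\ge j$ with $J_i\cap J_j\ne\emptyset$, we also take the set of ends of bundle $i$ with level in $J_j$. Each such $J_i$ contains $e_j$, so there are at most $\omega+1$ sets. The merger deletes a fraction $O(q\cdot q^{-9/2})\le1/(4q\omega^2)$ of each of them.

Every level lies in the intervals of at most $\omega^2$ mergers. Hence, until its stage ends, each bundle loses at most a $1/(4q)$ fraction of its ends, as required. Likewise at most $n/(4q)$ vertices of $P$ are lost in total. At the end there are at most $\omega$ cycles, and they retain all edges incident with $\Phi$. We delete the auxiliary edge, and the lemma follows from \eqref{eq:loss}.
\end{proof}

\section{Proof of Theorem~\ref{thm:close}}
We may assume that $t/k$ is smaller than a suitable absolute constant. We work with a family $\cF$ of disjoint paths and cycles, and write $w$ for its current number of vertices. For $s=t,t-1,\dots,1$, we turn a family with at most $s$ paths and $s+1$ cycles into one with at most $s-1$ paths and $s$ cycles. With $q=\lfloor(k/s)^{1/30}\rfloor$, this will cost a fraction $O(1/(qs))$ of the vertices. These fractions sum to $O((t/k)^{1/30})$, which proves the theorem. Since $c(G)\ge k$, we may stop as soon as $w<k$. Thus $w\ge k\ge q^{30}s$ throughout.

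Each step consists of at most one application of Lemma~\ref{lem:path}, followed by $O(q)$ applications of Lemma~\ref{lem:cycle}.

\begin{lemma}\label{lem:path}
If $\cF$ has exactly $s$ paths and at most $s+1$ cycles, then we can reduce the number of paths by one, creating $O(q)$ cycles and losing $O(w/(qs))$ vertices.
\end{lemma}
\begin{proof}
Put $L=\lceil w/(qs)\rceil$. If some path has at most $L$ vertices, delete it. Otherwise partition $V(\cF)$ into at most $(q+3)s$ subpaths with at most $L$ vertices each, called \emph{cells}. The $2s$ ends of the paths lie in distinct cells. The edges of $\cF$ that are not in cells are \emph{boundary edges}. The components of $G-V(\cF)$ are \emph{free components}.

Each end $z$ will own a \emph{territory} $U$, which is a union of cells and free components. Initially $U$ is the cell containing $z$. The territories will stay disjoint, and each will have at most $(q+5)/2$ cells. Consequently at least $w/3\ge k/3$ vertices lie outside $U$.

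Arrange the cells of $U$ into a path $P$ ending at $z$, by placing a new vertex before each cell. Let $\Phi$ be the set of new vertices. Let $H$ be obtained from $G\cup P$ by deleting the boundary edges inside $U$, and put $T=V(G)\setminus U$. A \emph{move} of $z$ is a path together with $O(q)$ cycles as in Lemma~\ref{lem:core}, missing at most $L$ vertices of $P$. Its \emph{exit} is its vertex in $T$. To \emph{perform} the move, delete its exit and $\Phi$, put what remains in place of the cells of $U$, and keep all boundary edges. The result is again a family of paths and cycles, in which $z$ is replaced by an end adjacent to the exit. Moves in disjoint territories can be performed simultaneously.

The end $z$ has more than $(q+3)s$ exits. Indeed, deleting that many vertices of $T$ leaves a $q^{20}$-system, because $G$ is $k$-connected and $|T|\ge k/3$. So Lemma~\ref{lem:core} gives a further exit.

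The ends now take turns in cyclic order. On its turn, $z$ adds unowned free components containing an exit to its territory for as long as it can. We stop if $z$ then has an exit in another territory. Otherwise two exits lie in the same unowned cell, and $z$ adds this cell, which ends its turn. As there are $2s$ ends, we stop before any territory exceeds $(q+5)/2$ cells.

So some end $z$ has an exit $u$ in the territory of another end $z'$. Perform the corresponding move of $z$. There are three cases.
\begin{itemize}
\item If $u$ lies in the cell containing $z'$, delete the part of that cell beyond $u$ and join the new end to $u$.
\item If $u$ lies in a free component, perform the move by which $z'$ acquired it, and join the two new ends through this component.
\item Otherwise $u$ lies in a cell in which $z'$ had two exits before acquiring it. Perform a move of $z'$ from that time with exit $u'\ne u$ in this cell. Join the new ends to $u$ and $u'$, and delete the edges and interior vertices of the subpath of the cell between $u$ and $u'$.
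\end{itemize}
In each case the number of ends drops by two, and at most $3L$ vertices are lost. Every new cycle either belongs to one of the moves or uses one of the $O(q)$ boundary edges at the two territories.
\end{proof}

\begin{lemma}\label{lem:cycle}
If $\cF$ has $O(qs)$ members, of which more than $s$ are cycles, then we can reduce the number of cycles by one, keeping the number of paths and losing $O(w/(q^2s))$ vertices.
\end{lemma}
\begin{proof}
Let $C$ be a shortest cycle of $\cF$, so $v(C)\le w/(s+1)$, and put $L=\lceil w/(q^2s)\rceil$. If $v(C)\le L$, delete $C$. Otherwise partition the other members into at most $2q^2s$ cells of at most $L$ vertices. These cover at least $k/2$ vertices. It suffices to find two disjoint paths, with interiors avoiding $\cF$, from an $L$-vertex subpath of $C$ to a single cell. They let us insert $C$ into that cell at a cost of at most $2L$ vertices.

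If $v(C)>2q^4s$, partition $C$ into at most $q^2$ subpaths of at most $L$ vertices. Menger's theorem gives more than $2q^4s$ disjoint paths from $C$ to the other members, and two of them join the same subpath to the same cell.

If $v(C)\le2q^4s$, then each $x\in V(C)$ has a fan of $k/3$ paths to the other members that avoids $C-x$. At least $(k/3-2q^2s)/L$ cells receive two of these paths. Since $k/3>4q^2s$, among any $L$ consecutive vertices of $C$ there are two, $x$ and $x'$, that each send two paths to the same cell. No single vertex separates $\{x,x'\}$ from this cell in the union of the four paths. So this union contains the two paths we need.
\end{proof}

\section{Proof of Theorem~\ref{thm:exit}}
We shall apply Lemma~\ref{lem:core} inside a highly connected part of the graph, where the cycles that split off can be merged back. To locate this part we combine P\'osa's rotations~\cite{Posa} with a standard argument from the theory of tree-width.

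\begin{proof}[\bf Proof of Theorem~\ref{thm:exit}.]
Put $D=H-T$. Until the end of the proof, neighborhoods are taken in $D$. We may assume that $P$ is a longest path in $D$ starting at $a$. An \emph{end} is the last vertex of a path that starts at $a$ and has vertex set $V(P)$. If an end has a neighbor in $T$, we are done. So every end has at least $r$ neighbors, all on $P$.

Suppose that $R$ contains an end $b$, and that $S\supseteq N(R)$ has fewer than $r/2$ vertices. Then $b$ has a neighbor $v$ such that neither $v$ nor its successor $v^+$, on the path ending at $b$, lies in $S$. Both lie in $R$. Replacing the edge $vv^+$ by $vb$ shows that
\begin{equation}\label{eq:rot}
R\setminus S\text{ contains an end.}
\end{equation}

Choose integers $K_0<K_1<\dots<K_h<r$, where $h=2\lceil10/\eps\rceil$ and each is sufficiently large in terms of $\eps$ and the previous one. Put $R_0=V(D)$. Among the subsets of $R_{i-1}$ that contain an end and have at most $K_i$ neighbors, let $R_i$ be one with the fewest vertices of $P$. For some $i$, the set $R_i\setminus R_{i+2}$ has at most $\eps n/10$ vertices of $P$. Write $U=R_i$, $R=R_{i+1}$ and $K=K_{i+1}$, and let $E$ be the set of ends in $R$.

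\medskip\noindent{\bf Claim.} \emph{If $|S|<K/2$, then $E\setminus S$ is nonempty and lies in one component $B(S)$ of $D-S$. This component contains all but at most $\eps n/10$ vertices of $U\cap V(P)$.}
\medskip

By \eqref{eq:rot} there is some $b\in E\setminus S$. Let $B$ be the component of any such $b$. By \eqref{eq:rot}, the set $(R\cap B)\setminus\{b\}$ contains an end, and its neighbors lie in $S\cup\{b\}\cup(N(R)\cap B)$. The minimality of $R$ gives $|N(R)\cap B|\ge K-|S|>K/2$. Only one component has this property. Moreover, $R\cap B$ contains an end and has at most $2K\le K_{i+2}$ neighbors, so it has at least as many vertices of $P$ as $R_{i+2}$. This proves the claim.

Call a set \emph{$j$-linked} if $D$ has $j$ disjoint paths from it to $E$. For $j\le K/2$, this is equivalent to meeting $B(S)$ whenever $|S|<j$. Hence two $j$-linked sets are joined by $j$ disjoint paths in $D$. Below we choose $j_1$, $q$ and $j_2$ in this order, each large in terms of $\eps$, $K_i$ and the earlier ones. We may assume that $K$ is much larger than all of them.

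We may take the last vertex of $P$ to be in $E$. Let $A=\{a\}\cup(N(U)\cap V(P))$, so $|A|\le K_i+1$. Since $E\subseteq V(P)$, for each $x\in A$ there is a minimal $j_1$-linked subpath $P_x$ of $P$ containing $x$. Fix the first vertices of $j_1$ disjoint $(P_x,E)$-paths, and call them a \emph{linking set}. By minimality, $P_x$ avoids $B(S_x)$ for some set $S_x$ of at most $j_1$ vertices. Put
\[
S=N(U)\cup\bigcup_{x\in A}S_x\qquad\text{and}\qquad B=B(S).
\]
Then $B\subseteq U$, and $B$ avoids every $P_x$. Apply the rotation in \eqref{eq:rot} with $S\cup N(R)$, and rename the result $P$. Its last vertex lies in $B$. The deleted edge had both ends in $B$, so each $P_x$ is still a subpath of $P$.

The graph $P-B$ consists of at most $|S|$ paths. Contract each of them to a vertex, and let $\Phi$ be the set of these vertices. Together with $H[B\cup T]$, the contracted path gives an $(r-|S|)$-system. Apply Lemma~\ref{lem:core} with $q\ge\max\{|S|,10/\eps\}$, undo the contractions, and close the $(a,T)$-path with an auxiliary edge. We get $O(q)$ disjoint cycles that miss at most $\eps n/10$ vertices of $P$ and contain every path of $P-B$. Every maximal subpath of $P$ outside $U$ ends in $A$. Hence each cycle with a vertex of $P-U$ contains a linking set.

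Suppose that two of the cycles are $j$-linked. Take $j$ disjoint paths between them in $D$, and shorten each to a path from the first cycle to another cycle, with interior avoiding all cycles. By the pigeonhole principle and Lemma~\ref{lem:merge}, we can merge the first cycle with another one and keep the auxiliary edge. We use this in two phases.

In the first phase we merge while two cycles are $j_2$-linked. As $j_2$ is large, we can do so without deleting any vertex of a linking set, and with a total loss of at most $\eps n/10$ vertices of $P$. Afterwards at most one cycle is $j_2$-linked. The others all avoid $B(S')$ for some set $S'$ of size $O(qj_2)<K/2$. By the claim, they contain at most $\eps n/10$ vertices of $U\cap V(P)$. Discard those among them that contain no linking set; these have no vertex of $P-U$. If the $j_2$-linked cycle exists, choose a linking set of size $j_1$ in it too.

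At most $|A|+1$ cycles remain. Each contains a linking set, and one contains the auxiliary edge. In the second phase we merge them all. As $j_1$ is large in terms of $|A|$ and $\eps$, we can do so while deleting in total at most half of each linking set and at most $\eps n/10$ vertices of $P$. In particular, every cycle stays $(j_1/2)$-linked, so the process can be completed. Deleting the auxiliary edge from the final cycle gives the required path.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
Fix $0<\eps\le1/2$ and put $\eta=\eps/100$. Let $G$ be $k$-connected with $k$ large, and suppose that two longest cycles $X,Y$ share $m\le(1-\eps)k$ vertices. Write $c=c(G)$ and $W=c/k\ge1$. We first describe a configuration that cannot occur in $G$, and then find it.

\subsection{Connectors}
\begin{define}
Let $S\subseteq V(G)$ and let $\Lambda$ be a positive integer. An {\bf $(S,\Lambda)$-connector} is a set $U\subseteq V(G)\setminus V(X)$ together with sets $A_0,\dots,A_\Lambda\subseteq S\setminus U$ such that
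\begin{itemize}
\item[(1)] $|A_0|\ge(1-\eta)k$;
\item[(2)] for $j<\Lambda$, each $v\in A_j$ is joined to at least $(1-\eta)k$ other vertices of $A_{j+1}$ by paths of length at least $(1+\eps/4)W$ with interior in $U$.
\end{itemize}
Connectors are {\bf disjoint} if their sets $U$ are disjoint.
\end{define}

\begin{lemma}\label{lem:chain}
For every $0<\delta\le1$ there are $\Lambda$ and $\theta>0$, depending only on $\delta$ and $\eps$, such that the following holds for large $k$. If $|S|\le\theta k^2$, then $G$ does not have $\delta k$ disjoint $(S,\Lambda)$-connectors.
\end{lemma}
\begin{proof}
Choose $\Lambda\ge1/\eta$ with $(1-C\Lambda^{-1/30})(1+\eps\delta/100)>1$, where $C$ is the constant in Theorem~\ref{thm:close}. Choose $\theta$ with $(2\Lambda+1)(\Lambda+1)\theta<\eta\delta/2$. Suppose that the connectors exist. By Theorem~\ref{thm:close}, it suffices to construct at most $k/\Lambda$ disjoint paths of total length at least $(1+\eps\delta/100)c$.

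Let $\cF$ initially consist of $X$ with one edge removed. We perform $\lceil\delta k/(8\Lambda)\rceil$ rounds, stopping early if the total length reaches $(1+\eta)c$. Each round adds at most one path to $\cF$, so there are never more than $k/\Lambda\le\eta k$ paths. A connector is \emph{available} if its set $U$ has never met $\cF$. Each round makes at most $2\Lambda+1$ connectors unavailable, so at least $\delta k/2$ are always available.

At the start of a round, consider the collection of available connectors. The \emph{ports} of a connector are the pairs $(v,j)$ with $v\in A_j$. A pair is \emph{popular} if it is a port of at least $2\Lambda+2$ connectors in the collection. Repeatedly remove from the collection a connector with more than $\eta k$ unpopular ports. Each pair is counted in at most $2\Lambda+1$ removals, so there are at most $(2\Lambda+1)(\Lambda+1)|S|/(\eta k)<\delta k/2$ of them. Thus the final collection is nonempty. For the rest of the round, popularity refers to this collection.

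Take a popular pair $(v,0)$. Make $v$ an end of a path of $\cF$, by deleting at most one edge or by adding $v$ as a trivial path. We now perform steps $j=0,\dots,\Lambda-1$. Before step $j$, some path of $\cF$ ends at a vertex $v$ with $(v,j)$ popular. At most $2j+1$ connectors have become unavailable in this round, so an available connector in the collection has $v\in A_j$. Call $u$ a \emph{candidate} if this connector joins $v$ to $u$ as in (2) and $(u,j+1)$ is popular. There are at least $(1-2\eta)k$ candidates.

If some candidate $u$ is outside $\cF$, append the path from $v$ to $u$ and continue from $u$. Otherwise orient every path of $\cF$, directing the one that ends at $v$ towards $v$. There are at least $(1-3\eta)k$ pairs $u,u'$ of consecutive candidates on a path, with $u$ first. For one such pair, the subpath between them has length at most
\[
\frac{(1+\eta)c}{(1-3\eta)k}\le(1+5\eta)W.
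\]
Delete its edges and interior vertices, and add the path from $v$ to $u$. By the choice of orientation no cycle is created. The number of paths is unchanged, and $u'$ is now an end, from which we continue.

Each step makes at most two connectors unavailable and increases the total length by at least $(\eps/4-5\eta)W=\eps W/5$. So each round gains at least $\Lambda\eps W/10$. After the last round the total length is at least $c-1+\eps\delta c/80\ge(1+\eps\delta/100)c$, as required.
\end{proof}

\subsection{An auxiliary graph}
If $c\le k^{1.9}$, put $S_0=V(X)$. Otherwise use Theorem~\ref{thm:MZ} to choose a set $S_0$ of $O(k^{3/2})$ vertices separating $X$ and $Y$. In both cases
\[
|S_0|=o(k^2)\qquad\text{and}\qquad|S_0\setminus V(X)|=O(k^{3/2}),\quad |S_0\setminus V(X)|=o(c).
\]
Let $H$ be the union of the components of $G-S_0$ that meet $Y$, with the following edges added. Whenever a subpath of $Y$ has nonadjacent ends in these components and its interior in $S_0\setminus V(X)$, we join its ends by a \emph{shortcut}. Then $H$ is disjoint from $X$, and $N_G(V(H))\subseteq S_0$.

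For $U\subseteq V(H)$, let $\overline U$ consist of $U$ and the interiors of the subpaths represented by shortcuts inside $U$. Paths and cycles of $H[U]$ expand to paths and cycles of $G[\overline U]$ that are at least as long. Disjoint sets $U$ have disjoint sets $\overline U$. Call $U$ \emph{light} if $|\overline U\setminus U|\le k^{2/3}$. In any family of disjoint sets, all but $o(k)$ are light. By Proposition~\ref{prop:short}, every cycle of $H$ has length at most $W_0:=\max\{k,2W\}$.

Put $x=\lceil(1+\eps/2)W\rceil-1\ge1$. The graph $Y-X$ gives at most $m$ disjoint paths in $H$ with $c-m-o(c)$ vertices in total. Cutting them up, we find at least
\[
\frac{c-m-o(c)-m(x-1)}{x}\ge\frac{(\eps/2-o(1))c}{x}\ge\frac{\eps k}{3}
\]
disjoint paths with $x$ vertices each. The next two lemmas make these paths much longer, while keeping linearly many of them.

\begin{lemma}\label{lem:start}
There is $\xi>0$, depending only on $\eps$, such that $H$ has $\eps k/8$ disjoint paths with at least $\max\{x,\xi W_0\}$ vertices each.
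\end{lemma}
\begin{proof}
Take $\Lambda,\theta$ from Lemma~\ref{lem:chain} for $\delta=\eps/10$, and put $\xi=\min\{\theta,\eta\}/2$. Since $x\ge\xi\cdot2W$, it suffices to find paths with at least $\max\{x,\xi k\}$ vertices. So assume $x<\xi k$. Choose $\lceil\eps k/4\rceil$ disjoint paths in $H$, each with between $x$ and $\lceil\xi k\rceil$ vertices, of maximum total size. If half of them have $\lceil\xi k\rceil$ vertices, we are done.

Otherwise at least $\eps k/10$ of them are light and have fewer vertices. Let $S$ consist of $S_0$ and the vertices of all the chosen paths, so $|S|\le\theta k^2$. If $P$ is one of these light paths, with ends $z,z'$, then by maximality all neighbors of $z$ and $z'$ in $G$ lie in $S$. Each of $z,z'$ has more than $(1-\eta)k+1$ neighbors outside $U=\overline{V(P)}$. Taking every $A_j$ to be the set of all these neighbors makes $U$ an $(S,\Lambda)$-connector, because $x+1\ge(1+\eps/2)W$. This contradicts Lemma~\ref{lem:chain}.
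\end{proof}

\begin{lemma}\label{lem:double}
Fix $0<\delta\le1$, let $k$ be large, and let $y\ge x$. If $H$ has $\delta k$ disjoint paths with $y$ vertices, then it has $\delta k/10$ disjoint paths with at least $1.4y$ vertices.
\end{lemma}
\begin{proof}
Suppose not, and take $N=\lceil\delta k\rceil$ of the given paths. Choose a family $\cL$ of paths with at least $1.4y$ vertices and a family $\cP$ of $N-2|\cL|$ given paths, all disjoint, with $|\cL|$ maximum. Then $|\cL|<N/10$ and $|\cP|>0.8N$. By maximality,
\begin{equation}\label{eq:max}
\text{every path in $H-V(\cL)$ with at least $1.4y$ vertices meets at least three members of $\cP$.}
\end{equation}

Call a path \emph{long} if it has at least $(1-\eps/8)y$ vertices. We give each $P\in\cP$ a territory $U_P$, initially $V(P)$. While an end of a long path in some $H[U_P]$ has a neighbor in an unassigned component of $H-V(\cL)-V(\cP)$, we add that component to $U_P$.

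When this stops, no end of a long path in $H[U_P]$ has a neighbor in another territory $U_Q$. A neighbor on $Q$ would let us continue along at least half of $Q$. A neighbor in a component assigned to $Q$ would let us pass through it and continue along the long path by which $Q$ acquired it. Both contradict \eqref{eq:max}. So the neighbors in $H-U_P$ of such ends all lie on $\cL$. Form a bipartite graph by joining each $P\in\cP$ to these neighbors.

Suppose that this graph has a matching of size at least $N/2$. Pair up consecutive matched vertices on each path of $\cL$, and join the corresponding long paths through the subpath between them. (Such pairing is also used to merge cycles in~\cite{MZ2}, following Segal and Verstra\"ete.) This gives at least $(N/2-|\cL|)/2\ge N/5$ disjoint paths with at least $1.4y$ vertices, a contradiction. So the bipartite graph has a vertex cover of size less than $N/2$. Let $S$ consist of $S_0$ and the vertices of $\cL$ in this cover. Then $|S|=o(k^2)$, and at least $N/4$ paths $P\in\cP$ are outside the cover and have light territories.

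Fix such a $P$ and write $U=U_P$. If a vertex outside $U$ is adjacent in $G$ to an end of a long path in $H[U]$, then it lies in $S$. Take $\Lambda$ from Lemma~\ref{lem:chain} for $\delta/4$, and choose $\eps'>0$ with $(1-\eps')^{\Lambda+1}\ge1-\eps/8$. Let $A_j$ be the set of vertices outside $\overline U$ that are adjacent in $G$ to an end of a path in $H[U]$ with at least $(1-\eps')^{j+1}y$ vertices. Thus $A_j\subseteq S$ for $0\le j\le\Lambda$.

Let $P'$ be any path in $H[U]$, with first vertex $a$. Let $Z$ be any set of at most $(1-\eta)k+1$ vertices outside $U$. Delete $Z$ and $\overline U\setminus U$ from $G$, add the shortcuts inside $U$, and let $T$ be the set of remaining vertices outside $U$. After deleting fewer than $\eta k/2$ more vertices, this graph is still connected and contains a vertex of $X$. So Theorem~\ref{thm:exit} applies with $\eps'$. As $Z$ was arbitrary, more than $(1-\eta)k+1$ vertices outside $\overline U$ can be reached from $a$ by paths of $H[U]$ with at least $(1-\eps')v(P')$ vertices, followed by one edge of $G$.

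With $P'=P$ this gives $|A_0|\ge(1-\eta)k$. Applied to a path witnessing $v\in A_j$, it joins $v$ to at least $(1-\eta)k$ other vertices of $A_{j+1}$ by paths of length at least
\[
(1-\eps/8)y+1\ge(1-\eps/8)(1+\eps/2)W\ge(1+\eps/4)W.
\]
So $\overline U$ is an $(S,\Lambda)$-connector, and we have contradicted Lemma~\ref{lem:chain}.
\end{proof}

\subsection{Completing the proof}
\begin{proof}[\bf Proof of Theorem~\ref{thm:main}.]
Apply Lemma~\ref{lem:start}, and then apply Lemma~\ref{lem:double} a number of times that depends only on $\eps$. We obtain a family $\cP$ of $N=\lceil\delta k\rceil\le k$ disjoint paths in $H$, each with $7\lceil7W_0\rceil$ vertices, where $\delta>0$ depends only on $\eps$. Divide each $P\in\cP$ into consecutive subpaths $I_1,B_1,I_2,B_2,I_3,B_3,I_4$ of equal size.

The parts of $P$ before and after $B_i$ can be separated in $H$ by a set $\Sigma_i(P)$ of at most two vertices. Otherwise three disjoint paths join them. We could then contract the two parts, apply Theorem~\ref{thm:MNZ}, and undo the contractions, obtaining a cycle of $H$ longer than $W_0$.

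Let $S'$ be the union of all the sets $\Sigma_i(P)$. Since $|S'|\le6N<7W_0$, each $I_i$ has a vertex outside $S'$. Let $K_i(P)$ be the component of $H-S'$ containing one such vertex. These four components are distinct, and $K_i(P)$ meets $P$ only in $I_i$ and the adjacent subpaths $B_{i-1},B_i$.

Call a component of $H-S'$ \emph{crowded} if it meets more than $100$ paths of $\cP$. Deleting $S'$ breaks $\cP$ into at most $7N$ paths, so there are at most $0.07N$ crowded components. Form a multigraph on them as follows. For each $P$ such that two of its components $K_i(P)$ are crowded, add one edge between two such components.

This multigraph has at most $0.14N$ edges. Otherwise, after successively removing two maximal forests, an edge remains whose ends are connected in both forests. Suppose that it comes from $P$ and joins $K_i(P)$ to $K_j(P)$, with $i<j$. The set $\Sigma_i(P)$ meets $P$, so it meets at most one other path of $\cP$. One of the two forests does not use the edge of that path. Following this forest connects $K_i(P)$ to $K_j(P)$ in $H-\Sigma_i(P)$, a contradiction.

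Hence at least $0.8N$ paths $P$ have three uncrowded components among their four. For each of them choose two uncrowded ones, $K_i(P)$ and $K_j(P)$ with $j\ge i+2$, and put $U_P=V(P)\cup K_i(P)\cup K_j(P)$. If $U_P$ meets $U_Q$, then a chosen component of one of these paths meets the other path. Each $P$ accounts for at most $200$ such pairs. So we can select $0.8N/401$ paths whose sets $U_P$ are disjoint. At least $N/600$ of the selected paths have $U_P$ light and $|V(P)\cap S'|\le k^{2/3}$.

Put $S=S_0\cup S'$, so $|S|=o(k^2)$, and consider one of these paths $P$. Each of its two chosen components avoids $X$, so it has at least $k$ neighbors in $G$. They all lie in $S$, and at most $2k^{2/3}$ of them lie in $\overline{U_P}$. Take distinct vertices $v,u\notin\overline{U_P}$ adjacent to $K_i(P)$ and $K_j(P)$, respectively. We can go from $v$ through $K_i(P)$ to $P$, along $P$, and then through $K_j(P)$ to $u$. This path contains $I_{i+1}$, so it has length more than $2W$. Taking each of $A_0,\dots,A_\Lambda$ to be the set of all neighbors of the two components outside $\overline{U_P}$, we see that $\overline{U_P}$ is an $(S,\Lambda)$-connector for every $\Lambda$. These $N/600$ disjoint connectors contradict Lemma~\ref{lem:chain}.
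\end{proof}

\section{Concluding remarks}
We have determined the minimum intersection of two longest cycles in a $k$-connected graph up to a factor $1+o(1)$. Conjecture~\ref{conj:smith} in its exact form remains open. Our error term tends to zero very slowly, mainly because of the hierarchy of constants in Section~5. An argument that tolerates any loss of length seems unlikely to distinguish $k-1$ from $k$, but a bound of the form $k-O(1)$ may be within reach.

We did not try to optimize the exponent in Theorem~\ref{thm:close}. The graph $K_{k,2k}$ has, for $t\le k$, a family of $t$ disjoint paths with $2k+t$ vertices, while its circumference is $2k$. So the exponent cannot exceed $1$. It would be interesting to know whether $c(G)\ge(1-O(t/k))p$ always holds, and whether $r=O(1/\eps)$ suffices in Theorem~\ref{thm:exit}.

\end{document}
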